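# Spherical Artin groups of types $D_n$, $E_n$, $F_4$ and $H_4$ are not CAT(0)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brady and McCammond showed that one natural complex for the Artin groups of types $D_4$, $F_4$ and $H_4$ is not CAT(0). We show that these groups, and those of types $D_n$ and $E_n$, act geometrically on no CAT(0) space. The same method gives a virtually CAT(0) group that is not CAT(0). We also disprove both directions of their Poset Curvature Conjecture.

## 1. Introduction

A group is *CAT(0)* if it acts geometrically (properly, cocompactly and isometrically) on a proper CAT(0) space. We allow finite kernels.

**Previous results.** Spherical Artin groups of rank at most 3 are CAT(0) [Br]. Brady and McCammond [BM] proved that a bounded graded poset of rank at most 4 has a CAT(0) orthoscheme complex if and only if it has no short spindles, and conjectured this in all ranks. They deduced that the Artin groups of types $A_4$ and $B_4$ are CAT(0), while the corresponding *complexes* of types $D_4,F_4,H_4$ are not. Choi [Ch] obtained negative results for other metrics on the complexes of types $D_4$ and $F_4$.

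Types $A_5$ [HKS] and $A_6$ [Je] are CAT(0), and hence so are their finite-index subgroups of types $B_5$ and $B_6$. Modular lattices have CAT(0) orthoscheme complexes [CCHO]. A recent preprint [OA] gives a non-spherical Artin group on 116 generators that is not CAT(0). To my knowledge, no smaller example and no spherical example was known.

**New results.**

**Theorem A.** *A spherical Artin group with an irreducible component of type $D_n$ $(n\ge4)$, $E_6$, $E_7$, $E_8$, $F_4$ or $H_4$ is not CAT(0).*

Together with the results above, this shows that a spherical Artin group of rank at most 6 is CAT(0) if and only if it has no such component. The only irreducible types left undecided are $A_n$ and $B_n$ with $n\ge7$.

Write $\mathrm{Mod}(S_{0,n})$ for the mapping class group of the $n$-punctured sphere, where punctures may be permuted.

**Theorem B.** *The groups $\mathrm{Mod}(S_{0,5})$ and $\mathrm{Mod}(S_{0,6})$, and the mapping class group of the closed surface of genus 2, are not CAT(0). The first has a CAT(0) subgroup of index 5.*

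Whether virtually CAT(0) groups are CAT(0) is recorded as a long-standing open question in [AHV]. Mapping class groups of genus at least 3 were known not to be CAT(0) [KL], whereas in genus 2 there is a proper semisimple action [Bri].

**Theorem C.** *There is a bounded graded poset of rank 6 with a short spindle and a CAT(0) orthoscheme complex. There is one of rank 7 with no short spindle whose orthoscheme complex is not CAT(0).*

**Method.** The boundary of a CAT(0) space has no closed local geodesic shorter than $2\pi$. We show that this forces the angles between certain commuting elements, in *any* geometric action, to be the orthoscheme angles (§§4–5). We then show that a short spindle gives a closed local geodesic in the boundary (§§6–7).

Translation-length computations and short circuits of flat sectors were used for Artin groups in [BC, CP, OA]. The existence of the spindles was first found by computer in [BM]. Here all computations are done by hand.

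## 2. Closed geodesics at infinity

Let $G$ act geometrically on a CAT(0) space $X$. We use the following standard facts [BH, II.1 and II.6–II.9].

**(F1)** The boundary $\partial X$ with the angular metric is CAT(1). Local geodesics of length at most $\pi$ are geodesics, and closed local geodesics have length at least $2\pi$. Boundaries of closed convex subsets embed isometrically. If $X$ is hyperbolic, distinct boundary points are at angle $\pi$.

**(F2)** If $T\le G$ is free abelian of rank $k$, then $\mathrm{Min}(T)=X_T\times\mathbb E^k$. The centralizer $C(T)$ preserves the splitting and acts by translations on $\mathbb E^k$. It acts geometrically on $\mathrm{Min}(T)$ [Ru], so $C(T)/T$ acts geometrically on $X_T$.

**(F3)** For commuting $g,h$, let $\langle g,h\rangle$ be the inner product of their translation vectors, and put $|g|^2=\langle g,g\rangle$. This pairing is symmetric and conjugation invariant, and $\langle g,\cdot\rangle$ is a homomorphism on all of $C(g)$. On passing from $X$ to $X_{\langle z\rangle}$ it becomes
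$$\langle g,h\rangle-\lambda(g)\lambda(h),\qquad \lambda=\langle z,\cdot\rangle/|z|.\tag{2.1}$$

**(F4)** The boundary of $\mathrm{Min}(T)$ is the spherical join $\partial X_T*\partial\mathbb E^k$. So if $\xi\in\partial\mathbb E^k$, and $\eta,\eta'\in\partial X_T$ are at angle $\pi$, the arcs $[\eta,\xi]$ and $[\xi,\eta']$ together form a geodesic.

The *angle* between two elements of infinite order is the angle between their attracting points. A cyclic sequence $g_1,\dots,g_n$ is a *tight cycle* if, for every $i$:

- $g_i$ and $g_{i+1}$ generate $\mathbb Z^2$;
- $X_{\langle g_i\rangle}$ is hyperbolic;
- $g_{i-1}$ and $g_{i+1}$ have no common nontrivial power modulo $\langle g_i\rangle$.

Inverting some of the $g_i$ preserves tightness.

**Lemma 2.1.** *The angles between consecutive elements of a tight cycle sum to at least $2\pi$.*

*Proof.* In a hyperbolic group, infinite-order elements with a common fixed point at infinity have a common nontrivial power. So $g_{i-1}$ and $g_{i+1}$ are at angle $\pi$ in $X_{\langle g_i\rangle}$. By (F4), the arcs between consecutive attracting points form a closed local geodesic. ∎

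**The five-punctured sphere.** An arc joining distinct punctures $i,j$ determines a Dehn twist $T_{ij}$ about the boundary of its neighbourhood. In $\mathrm{Mod}(S_{0,5})$, the group $C(T_{ij})/\langle T_{ij}\rangle$ is commensurable with $\mathrm{Mod}(S_{0,4})$, so it is virtually free. In it, twists about distinct curves have no common nontrivial power.

Hence a cyclic sequence of distinct arcs, with consecutive arcs disjoint, gives a tight cycle in any finite-index subgroup containing the twists. An example is the five sides of a pentagon through the punctures, taken in the order $1,3,5,2,4$. We also have the lantern relation [FM]
$$T_{ij}=T_{kl}T_{km}T_{lm},\tag{2.2}$$
for suitable arcs joining the other three punctures and disjoint from the arc $ij$.

Suppose $\mathrm{Mod}(S_{0,5})$ acts geometrically on a CAT(0) space. All pairs of disjoint arcs are equivalent, so they all give the same angle $\theta$. Pairing (2.2) with $T_{ij}$ gives $\cos\theta=1/3>\cos(2\pi/5)$. The pentagon then contradicts Lemma 2.1. So **$\mathrm{Mod}(S_{0,5})$ is not CAT(0).**

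## 3. Preliminaries on Artin groups

Let $A=A_S$ be a spherical Artin group with Coxeter group $W$. For $J\subseteq S$, let $\Delta_J$ be the Garside element of $A_J$, and put $z_J=\Delta_J^2$. We use the standard theory of [BS, De]. In particular, $A$ has cohomological dimension at most $|S|$.

Winding numbers about the mirrors define a $W$-equivariant homomorphism from the pure Artin group to the free abelian group on the reflections. It sends $z_J$ to the indicator function of the reflections in $W_J$. Call a family of conjugates of elements $z_J$ *independent* if their indicator functions and the constant function 1 are linearly independent. No nontrivial product of powers of such a family is central.

The next lemma is a special case of known results on normalizers; see [Pa].

**Lemma 3.1.** *If $|S\setminus J|=1$, then $A_J\times\langle z_S\rangle$ has index at most 2 in $C(z_J)$.*

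*Proof.* Every element becomes positive after multiplication by a power of $z_S$. So it suffices to show that if $z_Jg=gz$ with $g,z$ positive, then $g\in A_J\langle\Delta_S\rangle$. We induct on the length of $g$, for all such $J$ at once.

If $g$ begins with a letter of $J$, cancel that letter. Otherwise $g$ begins with the remaining generator $t$. Write $\Delta_S=\Delta_J\nu$; then $\nu$ begins with $t$. Every generator left-divides $z_Jg$, so $\Delta_S$ does, and thus $\nu$ left-divides $\Delta_Jg$. Hence every generator left-divides $\Delta_Jg$, and so $g=\nu g'$ with $g'$ positive. Now $z_{J'}g'=g'z$ for $J'=\Delta_S^{-1}J\Delta_S$, and induction applies. ∎

**Corollary 3.2.** *If $A_S$ is CAT(0), so is $A_J$ for every $J\subseteq S$.*

*Proof.* We may assume $|S\setminus J|=1$ and $J\neq\emptyset$. By (F2) and Lemma 3.1, $A_J\times\langle z_S\rangle$ is CAT(0). By (F2) again, so is its quotient by $\langle z_S\rangle$. ∎

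For the rest of §§3–7, $A$ is irreducible and $G=A/Z(A)$ acts geometrically on a CAT(0) space $X$.

Let $U\subset S$ be irreducible of corank one. Write $X_U=X_T$, where $T$ is the image of $Z(A_U)$, and put $\lambda_U=\langle z_U,\cdot\rangle/|z_U|$. Elements that commute in $G$ commute in $A$, since the length homomorphism is injective on $Z(A)$. So, by Lemma 3.1, $A_U/Z(A_U)$ acts geometrically on $X_U$.

**Lemma 3.3.** *If $T\le G$ is free abelian of rank $|S|-2$, then $X_T$ is hyperbolic.*

*Proof.* The kernel $A_0$ of the length homomorphism embeds with finite index in $G$. Since $A_0\times Z(A)\le A$, we have $\operatorname{cd}A_0\le|S|-1$. By [BH, II.6.12], $C(T)$ has a finite-index subgroup of the form $K\times T$. So $K$ has virtual cohomological dimension at most 1, and is virtually free by Stallings' theorem. ∎

Thus tightness can be checked by independence. Suppose $|S|=3$, and let $v$ be a parabolic subgroup of $W$ that has rank one or is irreducible of rank two. Then
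$$v\text{ and any two distinct proper parabolic subgroups incident to it are independent.}\tag{3.1}$$
Indeed, an irreducible dihedral group has at least three reflections. Also, two rank-two parabolic subgroups with a common reflection never cover all reflections, since $5<6$, $7<9$ and $9<15$ in types $A_3,B_3,H_3$.

### Noncrossing partitions

Let $S=S_0\sqcup S_1$ be the bipartition of the diagram. Let $\gamma_i\in W$ be the product of $S_i$, put $\gamma=\gamma_0\gamma_1$, and let $\delta\in A$ be the same word.

The interval $NC=[1,\gamma]$ in the absolute order is a graded lattice whose atoms are the reflections. It has a lift $w\mapsto\tilde w\in A$ with the following properties [Be, BW].

- Conjugation by $\gamma$ lifts to conjugation by $\delta$.
- For the subword $\gamma_J$, the interval $[1,\gamma_J]$ and its lift are those of $A_J$.
- Each coatom is conjugate to some $\gamma_J$ by a power of $\gamma$.

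If $w$ is irreducible or has rank two, put $z_w=\tilde w^{\,\mathrm{ord}(w)}$. By the properties above, the elements $z_w$ along a chain are simultaneously conjugate to elements $z_J$ with the sets $J$ nested. A rank-two element is *split* if it has exactly two atoms. Otherwise it is irreducible.

For $j\in S_{m\bmod2}$, let $\rho(j,m)=\gamma_0\gamma_1\gamma_0\cdots\alpha_j$, with $m$ factors applied to the unit simple root $\alpha_j$. For $0\le m<h$, where $h$ is the Coxeter number, these list the positive roots without repetition [St]. We label the reflections by the pairs $(j,m)$. In types $B_3,H_3,D_4,F_4,H_4$ we have $\gamma^{h/2}=-1$, so conjugation by $\gamma$ adds 2 to $m$ modulo $h$. The reflection formula gives
$$\rho(j,m+1)+\rho(j,m-1)=\sum_{i\in S_{m\bmod 2}}2\cos(\pi/m_{ij})\,\rho(i,m),\tag{3.2}$$
starting from $\rho(j,0)=\alpha_j$ and $\rho(j,-1)=-\alpha_j$. The atoms of $\gamma_{S\setminus\{k\}}$ are the reflections whose roots have $\alpha_k$-coefficient zero.

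## 4. Angles in rank three

In rank three, name the generators $a,b,c$ so that $m_{ab}\in\{3,4,5\}$, $m_{bc}=3$ and $m_{ac}=2$. Call the action *equilateral with character $\chi$* if $\chi:A\to\mathbb R$ is a homomorphism and
$$\langle s,s\rangle=\chi(s)^2,\qquad \langle a,c\rangle=-\tfrac12\chi(a)\chi(c),\qquad \langle s,z_J\rangle=\tfrac14\chi(s)\chi(z_J)\tag{4.1}$$
for $J=\{a,b\},\{b,c\}$ and $s\in J$. Since $|z_J|^2=\chi(z_J)^2/4$, all the numbers $\chi(s)$ and $\chi(z_J)$ are nonzero.

In type $B_3$, put $P=\{a,b\}$ and
$$\kappa=\frac{\langle a,\Delta_P\rangle}{\langle b,\Delta_P\rangle},\qquad I_s=\langle s,s\rangle-\tfrac12\langle s,\Delta_P\rangle+\langle a,c\rangle\quad(s\in P).$$
An equilateral action has $\kappa=\chi(a)/\chi(b)$ and $I_b=\frac34\chi(b)(\chi(b)-\chi(a))$.

**Proposition 4.1.** *In type $A_3$, every geometric action of $G$ is equilateral. In type $B_3$, one of the following holds:*

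1. *the action is equilateral;*
2. *$0<\kappa<1$ and $I_a=0$;*
3. *$\kappa=-2$.*

*Proof.* Label the punctures of $S_{0,5}$ by $0,\infty,1,2,3$. In type $A_3$, $G$ is the stabilizer of $\infty$ in $\mathrm{Mod}(S_{0,5})$. In type $B_3$, it is the stabilizer of both $0$ and $\infty$ [CC].

Consider type $B_3$ first. Here $a=T_{01}$, $b^2=T_{12}$, $c^2=T_{23}$, $\Delta_P=T_{\infty3}$ and $z_{\{b,c\}}=T_{0\infty}$. Lengths and angles depend only on the types of the arcs. With $i,j,k\in\{1,2,3\}$, scale so that $|T_{ij}|=1$, and put $x=|T_{0i}|$ and $y=|T_{\infty i}|$. Name the angles as follows.

| disjoint arcs | $0i,\ \infty j$ | $\infty i,\ jk$ | $0i,\ jk$ | $0\infty,\ ij$ |
|---|---|---|---|---|
| angle | $\pi/2-\alpha$ | $\pi/2-\beta$ | $\pi/2-\psi$ | $\pi/2-\varphi$ |
| cosine | $u=\sin\alpha$ | $v=\sin\beta$ | $w=\sin\psi$ | $f=\sin\varphi$ |

Pairing each lantern relation with its left side gives $|T_{0\infty}|=3f$, so $f>0$, and
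$$x=2uy+w,\qquad y=2ux+v,\qquad 1-3f^2=wx+vy.\tag{4.2}$$

*Inequalities.* Put $1,2,3$ on the equator and $0,\infty$ at the poles. The three equatorial arcs and the three meridians through their midpoints form a tight 6-cycle. Hence $\varphi\le\pi/6$.

The pentagons $(0,\infty,1,2,3)$ and $(0,1,\infty,2,3)$ have complementary angles $(\alpha,\beta,\psi,\varphi,\varphi)$ and $(\alpha,\beta,\psi,\alpha,\alpha)$. By inverting twists we can change any even number of signs. By Lemma 2.1, each resulting sum is at most $\pi/2$. With $e=\max(\varphi,|\alpha|)$, this gives
$$|\beta\pm\psi|\le\pi/2-(2e\pm\alpha).\tag{4.3}$$
In particular $|\alpha|\le\pi/6$. So $E=\sin e$ satisfies $\max(f,|u|)=E\le1/2$.

*Case $|u|=1/2$.* By (4.2), $v=-2uw$ and $w^2=1-3f^2\ge1/4$. By (4.3), $2|\psi|\le\pi/3$. Hence $|v|=|w|=f=1/2$ and $8uvw=-1$.

Put $\chi(a)=-2xw$ and $\chi(b)=\chi(c)=1/2$. The last equation of (4.2) gives $\chi(\Delta_P)=4vy$. Then (4.1) follows from
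$$\langle a,c\rangle=xw/2,\quad \langle a,\Delta_P\rangle=xyu,\quad \langle b,\Delta_P\rangle=yv/2,\quad \langle b,z_{\{b,c\}}\rangle=3/8.$$

*Case $|u|<1/2$.* View (4.2) as a homogeneous linear system with solution $(x,y,1)$. Its determinant vanishes:
$$(1-3f^2)(1-4u^2)=v^2+w^2+4uvw.$$
With $F_\pm=\cos(\beta\pm\psi)\mp2u$, this reads $F_+F_-=3f^2(1-4u^2)$.

By (4.3), $F_\pm\ge L_\pm$, where
$$L_\pm=\sin(2e\pm\alpha)\mp2u=\sin2e\cos\alpha\mp u(1+2E^2).$$
We have $L_++L_->0$ and
$$L_+L_-=3E^2(1-4u^2)+(E^2-u^2)(1-4E^2)\ \ge\ 3f^2(1-4u^2)>0.$$
So $L_\pm>0$, and equality holds throughout. Thus both inequalities (4.3) are equalities, and $E=|u|$ or $E=1/2$. It follows that $(v,w)$ or $(w,v)$ equals $\varepsilon(1-2E^2,-u)$, for a sign $\varepsilon$.

In the first case, (4.2) gives
$$(1-4u^2)x=\varepsilon u(1-4E^2),\qquad (1-4u^2)y=\varepsilon(1-2E^2-2u^2).$$
Since $x,y>0$, we get $E=|u|<1/2$, then $\varepsilon=y=1$, and then $x=u=E$. Hence $\kappa=2xu/v=2E^2/(1-2E^2)\in(0,1)$ and $I_a=x^2-xyu/2+xw/2=0$.

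In the second case, by symmetry, $x=1$, $y=u=E$ and $v=-E$. Hence $\kappa=-2$.

In type $A_3$, apply this analysis to the stabilizer of $0$. The extra symmetry gives $u=v=f$ and $x=1$, which excludes the last two solutions. So $u=v=f=1/2$ and $w=-1/2$. This is (4.1), with $\chi=1/2$ on each generator. ∎

**Proof of Theorem B.** We treated $\mathrm{Mod}(S_{0,5})$ in §2. The stabilizer of a puncture has index 5, and is CAT(0) by [Br] and (F2).

Suppose $\mathrm{Mod}(S_{0,6})$ acts geometrically on a CAT(0) space $X$. A twist $T_{ij}$ equals the full twist on the other four punctures, which is a product of six twists $T_{kl}$. So the angle between the twists of two disjoint arcs has cosine $1/6$.

Let $\sigma$ be the half twist with $\sigma^2=T_{ij}$. Then $C(\sigma)/\langle\sigma\rangle$ is the group $G$ of type $A_3$. By (2.1), the angle in $X_{\langle\sigma\rangle}$ between its commuting generators has cosine
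$$\frac{1/6-1/36}{1-1/36}=\frac17.$$
Proposition 4.1 says that this cosine is $-1/2$, a contradiction.

Finally, suppose the genus 2 group acts geometrically on a CAT(0) space. Its quotient by the hyperelliptic involution is $\mathrm{Mod}(S_{0,6})$ [FM]. This quotient would act geometrically on the convex fixed set of the involution, which is impossible. ∎

## 5. Angles in rank four

**Proposition 5.1.** *Let $A$ have type $D_4$, $F_4$ or $H_4$. There is a homomorphism $\chi:A\to\mathbb R$ such that, for each irreducible $U\subset S$ of rank three, the action on $X_U$ is equilateral with character $\chi$, and $\lambda_U=\pm\chi/\sqrt8$ on $A_U$.*

*Proof.* In types $F_4$ and $H_4$, number the generators $s_1,\dots,s_4$ along the diagram, with $m_{12}=5$ in type $H_4$. In both types the commuting pairs $\{s_2,s_4\}$, $\{s_1,s_4\}$ and $\{s_1,s_3\}$ are conjugate, by $\Delta_{\{s_1,s_2\}}$ and $\Delta_{\{s_3,s_4\}}$.

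**Step 1.** *Each action on $X_U$ is equilateral. Its character $\chi_U$ and the map $\lambda_U$ are nonzero multiples of the restriction of one homomorphism $A\to\mathbb R$ that does not depend on $U$.*

In types $D_4$ and $H_4$ the generators of each $A_U$ are conjugate, so only the first assertion needs proof. For $D_4$ it is Proposition 4.1.

*Type $H_4$.* Consider the relation
$$3\langle b,b\rangle-\langle b,z_{\{b,c\}}\rangle+3\langle a,c\rangle=0.\tag{5.1}$$
It holds in $X_U$ for $U$ of type $A_3$, and it is unaffected by the correction term in (2.1). By conjugacy, it therefore holds in $X_U$ for $U$ of type $H_3$.

Work in this last space, scaled so that the generators have length 1. Let $\theta_2$, $\theta_3$ and $\theta_5$ be the angles of the pairs $(a,c)$, $(b,z_{\{b,c\}})$ and $(b,z_{\{a,b\}})$. If $J$ is an edge labelled $m$ and $s\in J$, then $|z_J|^2=2m\langle s,z_J\rangle$. Hence $\langle s,z_J\rangle=2m\cos^2\theta_m$ and $\theta_m<\pi/2$. So (5.1) says that $\theta_2=2\theta_3$.

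We have $\Delta_U=(acbab)^3$, because this word has 15 letters and $acbab$ has eigenvalues $-1,e^{\pm i\pi/3}$ in $W_U$. Put $p=baba$ and $q=cb$, so that $pbp^{-1}=a$ and $qcq^{-1}=b$. Then
$$\Delta_U=a\cdot c\cdot\big(pq\,a\,(pq)^{-1}\big)\cdot\big(p\,z_{\{b,c\}}b^{-2}p^{-1}\big)\cdot\big(z_{\{a,b\}}a^{-2}\big).$$
Each of the five factors commutes with $a$. Pairing with $a$ gives
$$0=-3+2\cos\theta_2+6\cos^2\theta_3+10\cos^2\theta_5,$$
that is, $\cos\theta_2=-2\cos^2\theta_5$.

By Lemma 3.3 and (3.1), the cycles
$$(a,\ z_{\{a,b\}},\ b,\ z_{\{b,c\}},\ c)\quad\text{and}\quad(z_{\{a,b\}},\ a,\ c^{-1},\ z_{\{b,c\}}^{-1},\ bc^{-1}b^{-1},\ bab^{-1})$$
are tight. The first gives $\theta_2\ge\pi-\theta_5$. Hence $2\cos^2\theta_5\ge\cos\theta_5$, and so $\theta_5\le\pi/3$. The second gives $\theta_2\le\theta_3+\theta_5$, that is, $\theta_2\le2\theta_5$. Therefore $\theta_3=\theta_5=\pi/3$ and $\theta_2=2\pi/3$, and the action is equilateral.

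*Type $F_4$.* Put $P=\{s_2,s_3\}$, $U=P\cup\{s_4\}$ and $V=P\cup\{s_1\}$. In $X_{\langle z_P\rangle}$, consider the cycle
$$(s_2,\ z_U,\ s_3s_2s_3^{-1},\ \Delta_Vz_U\Delta_V^{-1}).$$
The longest element of $W_V$ sends $\alpha_4$ to a root of full support, so it does not normalize $W_U$. Thus $W_U$ and its conjugate meet in $W_P$, and together they contain 14 of the 24 reflections. Also $s_2$ and $s_3s_2s_3$ are two of the four reflections of $W_P$. By independence and Lemma 3.3, the cycle is tight.

Conjugating by $s_3$ and by $\Delta_V$ shows that its four angles have a common value $\theta$. Lemma 2.1 gives $4\theta\ge2\pi$ and, after inverting two opposite elements, $4(\pi-\theta)\ge2\pi$. So $\theta=\pi/2$.

In $X_{\langle z_P\rangle}$, the homomorphism $\langle z_U,\cdot\rangle$ therefore vanishes on $s_2$ and on $z_P$, and hence on $A_P$. By (2.1), $\lambda_U|_{A_P}$ is a multiple of $\langle\cdot,\Delta_P\rangle$ computed in $X$. Hence so is $\langle\cdot,\Delta_P\rangle$ computed in $X_U$. Both multiples are nonzero, because $\lambda_U(z_U)\ne0$ and $\Delta_P$ has positive length in $X_U$. The same holds for $V$. The roles of $s_2$ and $s_3$ are exchanged in $V$, so $\kappa_U\kappa_V=1$.

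If $\kappa_U=-2$, then $\lambda_U(z_U)=6(\lambda_U(s_2)+2\lambda_U(s_3))=0$, which is false.

Suppose case 2 of Proposition 4.1 holds for $U$. Then $\kappa_V>1$, so the action on $X_V$ is equilateral and has $I_b\ne0$. But $I_a$ and $I_b$ are unaffected by the correction term in (2.1). So $I_a$ in $X_U$ and $I_b$ in $X_V$ both equal
$$\langle s_2,s_2\rangle-\tfrac12\langle s_2,\Delta_P\rangle+\langle s_2,s_4\rangle,$$
computed in $X$. This contradicts $I_a=0$.

So the action on $X_U$ is equilateral, and by symmetry so is the action on $X_V$. By (4.1), their characters are proportional to $\langle\cdot,\Delta_P\rangle$ on $A_P$. This completes Step 1.

**Step 2.** Write $\lambda_U=\mu_U\chi_U$. For an edge $P\subset U$ and $s\in P$, we have in $X$
$$\langle s,s\rangle=(1+\mu_U^2)\chi_U(s)^2,\qquad \langle s,z_P\rangle=(\tfrac14+\mu_U^2)\chi_U(s)\chi_U(z_P).$$
The ratio $\chi_U(z_P)/\chi_U(s)$ is nonzero and independent of $U$. So these equations determine $\mu_U^2$ and $\pm\chi_U$. Any two of the sets $U$ share an edge. We may therefore take all $\chi_U$ to be restrictions of one $\chi$, and all $\mu_U^2$ equal to one number $\mu^2$.

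**Step 3.** *We have $\mu^2=1/8$.*

Let $P$ consist of two leaves in type $D_4$, be $\{s_2,s_3\}$ in type $F_4$, and be $\{s_1,s_2\}$ in type $H_4$. Let $K,K'$ be the three-element subsets of $S$ containing $P$. Put $k=2,2,5$ in the three types respectively. Then
$$\Delta_S=\Delta_P\,(\Delta_P^{-1}\Delta_K\,\Delta_P^{-1}\Delta_{K'})^k.\tag{5.2}$$

To see this, note that $\Delta_P^{-1}\Delta_K$ and $\Delta_P^{-1}\Delta_{K'}$ are positive, and their images in $W$ permute the simple roots of $P$. They act on the plane fixed by $W_P$ as reflections in lines at angle $\pi/2k$. So the right side of (5.2) makes every positive root negative. It has $12$, $24$ or $60$ letters, so it is $\Delta_S$.

Every factor in (5.2) commutes with $z_P$. Put $\ell=\langle z_P,\cdot\rangle/\chi(z_P)$. By (4.1) and (2.1):

- $\ell(\Delta_P)=(\mu^2+\frac14)\chi(\Delta_P)$;
- $\ell(\Delta_K)=\mu^2\chi(\Delta_K)$ if $K$ is irreducible;
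- $\ell(s)=(\mu^2-\frac12)\chi(s)$ if $K=P\cup\{s\}$ is reducible, in which case $\Delta_K=\Delta_Ps$.

Since $\Delta_S$ is central, $\ell(\Delta_S)=0$. This gives $12\mu^2=\frac32$ in type $D_4$ and $60\mu^2=\frac{15}2$ in type $H_4$. In type $F_4$ we have $\chi(\Delta_S)=6\chi(\Delta_P)\neq0$, and it gives $6\mu^2=\frac34$. ∎

## 6. Antipodal points in rank three

In this section $|S|=3$ and $\delta=acb$. Let $\Gamma$ be the incidence graph of the atoms and coatoms of $NC$, with edges of length $\pi/3$. Since $NC$ is a lattice, $\Gamma$ has girth at least 6. We use two published results.

**Brady's complex** ([Br], [BM, §8]). The group $G$ acts geometrically on a CAT(0) complex $Y$ of equilateral triangles. Its vertices are the cosets $g\langle\delta\rangle$. Its triangles are represented by $\{g,g\tilde r,g\tilde y\}$, where $r<y$ is an edge of $\Gamma$. Its vertex links are $\Gamma$.

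**Quasiflats** ([BKS, Theorems 1.1 and 4.1 and the proof of the latter]). Every quasi-isometrically embedded plane in $Y$ is at finite Hausdorff distance from a union of triangles $Q$ that is locally isometric to $\mathbb E^2$ outside a compact set. The area of $Q$ in any ball of radius $R$ is at most $C(1+R)^2$, for a constant $C$.

Let $H\cong\mathbb Z^2$ be generated by $a$ and $c$. Let $F\subset X$ be a flat plane on which $H$ acts by translations.

**Lemma 6.1.** *Let $\zeta\in\partial F$ and $\eta\in\partial X$, with $0<\angle(\zeta,\eta)<\pi$ and $[\zeta,\eta]\cap\partial F=\{\zeta\}$. Then $\zeta$ is an endpoint of an axis of $a$ or of $c$.*

*Proof.* **A half-plane leaves $F$.** Fix $o\in F$. Let $p_t$ be the point at distance $t$ on the ray from $o$ to $\eta$, and let $\sigma_t$ be the ray from $p_t$ to $\zeta$. The function $d_t(s)=d(\sigma_t(s),F)$ is convex and nonincreasing, with $d_t(0)\le t$. So its slope at $s$ has absolute value at most $t/s$.

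Take any asymptotic cone of $X$ based at $o$, with scales $t\to\infty$. The Euclidean cone over $\partial X$ embeds isometrically in it, and $F$ converges to the cone over $\partial F$. The rays $\sigma_t$ converge to the unique ray from $\eta$ asymptotic to $\zeta$. This is the ray $\eta+s\zeta$ in the flat sector over $[\zeta,\eta]$, and it misses the cone over $\partial F$. Hence $d_t(st)\to\infty$ for each fixed $s\ge0$.

Fix $R>0$. Either some $d_t$ stays above $R$, or for all large $t$ there is $s_t$ with $d_t(s_t)=R$, and then $s_t/t\to\infty$. In both cases there are longer and longer subsegments of rays to $\zeta$ on which the distance to $F$ tends to a constant that is at least $R$. Translate them by $H$ and take a limit. We get a line with endpoint $\zeta$ at constant distance at least $R$ from $F$. Together with its projection to $F$, it bounds a flat strip [BH, II.2.12].

Let $R\to\infty$ and translate by $H$ again. We obtain a flat half-plane $\Pi$, bounded by a line $L\subset F$ with endpoint $\zeta$. The nearest-point projection $\pi_F$ restricts on $\Pi$ to the orthogonal projection to $L$. Let $F^+\subset F$ be a half-plane bounded by $L$. For $p\in\Pi$ and $q\in F$,
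$$d(p,q)^2\ge d(p,\pi_Fp)^2+d(\pi_Fp,q)^2.$$
So $\Pi\cup F^+$ is a bi-Lipschitz plane, and those of its points within distance $R$ of $F$ are within distance $R$ of $F^+$.

**Transfer to $Y$.** The triangles $\{g,ga,gac\}$ and $\{g,gc,gac\}$, for $g\in H$, form a flat $F_Y\subset Y$. Indeed, their link at each vertex is the 6-cycle $(a,ac,c,cb,b,ab)$. Each *diagonal* edge $\{g,gac\}$ lies in only two triangles of $Y$, because $ac$ has only two atoms.

Take a coarsely equivariant quasi-isometry $X\to Y$. On $F$ it is at bounded distance from an $H$-equivariant affine map $F\to F_Y$. Let $F_Y^+$ be the image of $F^+$ under this affine map. We must show that the boundary line of $F_Y^+$ is parallel to the direction of $a$ or of $c$.

Apply the quasiflat theorem to the image of $\Pi\cup F^+$. The resulting complex $Q$ has the following property. For every sufficiently large $D$ there is $D'$ such that
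$$F_Y^+\subset N_D(Q),\qquad Q\cap N_D(F_Y)\subset N_{D'}(F_Y^+),\tag{6.1}$$
where $N$ denotes a closed neighbourhood.

Translate $Q$ by a sequence in $H$ that tends to infinity and moves $F_Y^+$ a bounded Hausdorff distance. A subsequence converges to a subcomplex $Q'$ that still satisfies (6.1) and the area bound, and is locally isometric to $\mathbb E^2$ everywhere. Its vertex links are 6-cycles, so it is locally convex and its components are flats. By the area bound, there are finitely many components.

For each component $E$, the set $C_E=F_Y\cap N_D(E)$ is closed and convex. By (6.1), the union of the recession cones of the nonempty sets $C_E$ is exactly the recession cone of $F_Y^+$, a half-plane. Those cones that have nonempty interior already cover it. Let $C_E$ have such a cone.

We claim that $E$ meets $F_Y$. Otherwise $\pi_{F_Y}(E)$ would lie in the 1-skeleton, since open triangles are open in $Y$. But $\pi_{F_Y}\circ\pi_E$ moves points of $C_E$ by at most $D$, and $C_E$ contains arbitrarily large discs. By degree, its image contains an open subset of $F_Y$. This proves the claim.

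Since $d(\cdot,E)$ is convex, $E\cap F_Y$ has the same recession cone as $C_E$. So it is a two-dimensional convex subcomplex of $F_Y$. If it contains a diagonal edge, it contains both adjacent triangles. Hence its boundary edges are parallel to $a$ or $c$, and its recession cone is a union of quadrants of the $(a,c)$ coordinate system.

The recession cone of $F_Y^+$ is therefore a union of such quadrants. So its boundary line is parallel to $a$ or $c$. ∎

Now suppose the action is equilateral with character $\chi$. For an atom or irreducible coatom $w$, define the rescaled translation vector
$$\hat w=\frac{\operatorname{rank}(w)}{\chi(z_w)}\,z_w.\tag{6.2}$$
For a split element $y$ with atoms $r,r'$, put $\hat y=\hat r+\hat r'$. Let $\eta_w\in\partial X$ be the direction of $\hat w$. By (4.1), each edge $r<y$ of $\Gamma$ satisfies
$$|\hat r|=|\hat y|=1,\qquad\langle\hat r,\hat y\rangle=\tfrac12.\tag{6.3}$$

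**Proposition 6.2.** *If $x$ is a split coatom and $y$ is a coatom sharing no atom with $x$, then $\angle(\eta_x,\eta_y)=\pi$.*

*Proof.* By (6.3), the map $w\mapsto\eta_w$ extends to a map $\Gamma\to\partial X$ that is isometric on edges. It sends non-backtracking paths to local geodesics. At a split coatom this is clear. At the other vertices it follows from (3.1), Lemma 3.3 and (F4). So vertices three edges apart have images at angle $\pi$.

We check that each atom of a split coatom is within three edges of every coatom. In type $A_3$, these atoms are the sides of the square in the usual picture of noncrossing partitions. Any two sides lie under a common coatom, and each coatom contains a side.

In types $B_3$ and $H_3$, put $a_i=(a,2i)$, $b_i=(b,2i-1)$ and $c_i=(c,2i)$, with $i$ taken modulo 3 or 5. By (3.2), the coatoms are $\{a_i,c_i\}$, $\{c_{i-1},b_i,c_i\}$, and
$$\{a_{i-1},b_i,a_i,c_{i+1}\}\ \text{ in type }B_3,\qquad \{a_{i-1},b_i,a_i,c_{i+1},c_{i+3}\}\ \text{ in type }H_3.$$
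Each coatom contains some $c_j$, and each $a_i$ or $c_i$ shares a coatom with each $c_j$. This completes the check.

After conjugating, we may assume $x=ac$. Then $\angle(\eta_a,\eta_y)=\angle(\eta_c,\eta_y)=\pi$. In particular, $\eta_y$ is not on the arc $[\eta_a,\eta_c]$. Suppose $\angle(\eta_x,\eta_y)<\pi$. The geodesic $[\eta_x,\eta_y]$ meets $\partial F$ in an initial segment. By Lemma 6.1, this segment cannot end in the interior of $[\eta_a,\eta_c]$. So the geodesic passes through $\eta_a$ or $\eta_c$ and has length at least $\pi$, a contradiction. ∎

## 7. Proof of Theorem A

**Lemma 7.1.** *In types $D_4,F_4,H_4$, the lattice $NC$ has three irreducible coatoms with no common atom whose pairwise meets have rank two. At least two of these meets are split.*

*Proof.* Identify each element with its set of atoms. Write $(j;m,m',\dots)$ for the atoms $(j,m),(j,m'),\dots$, and $U[k]$ for the shift of $U$ by $m\mapsto m+k$. The tables give one root coefficient of $\rho(j,m)$, computed from (3.2) for successive $m\ge0$ of the appropriate parity.

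*Type $D_4$.* Here $h=6$. Let $S_0=\{1,2,3\}$ be the leaves and $S_1=\{0\}$. The $\alpha_1$-coefficients are $1,0,1$ for $j=1$; they are $0,1,0$ for $j=2,3$; and they are $1,1,0$ for $j=0$. So
$$U=\{(0;5),\ (1;2),\ (2;0,4),\ (3;0,4)\}$$
is a coatom of type $A_3$. The pairwise intersections of $U,U[2],U[4]$ are $\{(2,m),(3,m)\}$ for $m=0,2,4$.

For $F_4$ and $H_4$, take $S_0=\{2,4\}$, and let $\tau$ be the golden ratio. The $\alpha_4$-coefficients are as follows.

| $j$ | $F_4$, $m\le11$ | $H_4$, $m\le14$ |
|---|---|---|
| 1 | $0,\sqrt2,0,\sqrt2,0,0$ | $0,\tau,1,\tau,\tau^2,\tau,\tau^2$ |
| 2 | $0,\sqrt2,\sqrt2,\sqrt2,\sqrt2,0$ | $0,1,\tau,\tau,\tau^2,\tau^2,\tau^2,2\tau$ |
| 3 | $1,1,2,1,1,0$ | $1,0,\tau,\tau,1,\tau^2,\tau$ |
| 4 | $1,0,1,1,0,1$ | $1,0,0,\tau,0,1,\tau,0$ |

In type $H_4$ the values at $m=15$ equal those at $m=13$, so the table is symmetric under $m\mapsto28-m$.

*Type $F_4$.* Here $h=12$, and
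$$U=\{(1;1,5,9,11),\ (2;0,10),\ (3;11),\ (4;2,8)\}$$
is a coatom of type $B_3$. The $\alpha_1$-coefficients are obtained by $(j,m)\mapsto(5-j,m+1)$. A further shift by 6 gives another coatom of type $B_3$:
$$V=\{(1;3,9),\ (2;6),\ (3;5,7),\ (4;0,4,6,8)\}.$$
The pairwise intersections of $U,U[2],V$ are
$$\{(1;1,11),(2;0)\},\qquad\{(1;9),(4;8)\},\qquad\{(1;3),(4;4)\}.$$

*Type $H_4$.* Here $h=30$, and
$$U=\{(1;1,27,29),\ (2;0,28),\ (3;3,25,29),\ (4;2,4,8,14,20,24,26)\}$$
is a coatom of type $H_3$. The pairwise intersections of $U,U[2],U[16]$ are
$$\{(1;1,29),(2;0),(4;4,26)\},\qquad\{(4;20,24)\},\qquad\{(4;6,10)\}.$$

In each type the three intersections are pairwise disjoint. Each has at least two atoms, and at least two of them have exactly two. ∎

**Proof of Theorem A.** The diagrams $D_n$ and $E_n$ contain $D_4$. By Corollary 3.2, it suffices to treat $D_4$, $F_4$ and $H_4$. If $A$ is CAT(0), then by (F2) the group $G=A/Z(A)$ acts geometrically on a CAT(0) space $X$.

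Take $\chi$ from Proposition 5.1 and $U_1,U_2,U_3$ from Lemma 7.1. Put $y_i=U_i\wedge U_{i+1}$, with indices modulo 3. Define the vectors $\hat w$ in $X$ by (6.2), again adding the two atom vectors when $w$ is split. Let $\xi_w\in\partial X$ be their directions. Consider the hexagon
$$\xi_{U_1},\ \xi_{y_1},\ \xi_{U_2},\ \xi_{y_2},\ \xi_{U_3},\ \xi_{y_3}.$$

*Its length.* Let $y<U$ be a side, and let $r<y$ be an atom. By Proposition 5.1, the components of $\hat r$ and $\hat y$ in the direction $\xi_U$ are $1/\sqrt8$ and $2/\sqrt8$. Their components in $X_U$ satisfy (6.3). So every side has length $\arctan\sqrt2<\pi/3$, and the hexagon is shorter than $2\pi$.

*It is locally geodesic at $\xi_{U_i}$.* The elements $y_{i-1}$ and $y_i$ are coatoms of $[1,U_i]$ with no common atom, and at least one of them is split. By Proposition 6.2, their directions in $\partial X_{U_i}$ are at angle $\pi$. Now apply (F4).

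*It is locally geodesic at $\xi_{y_i}$.* Put $y=y_i$ and choose an atom $r<y$. Let $T\cong\mathbb Z^2$ be generated by $z_r$ and $z_y$. In $X$ we have
$$\langle\hat y,\hat r\rangle=\tfrac12+\tfrac28=\tfrac34,\qquad\langle\hat y,\hat y\rangle=1+\tfrac48=\tfrac32.$$
These are in the same ratio $1:2$ as the components of $\hat r$ and $\hat y$ along $\xi_{U_i}$, and along $\xi_{U_{i+1}}$. So in $\mathrm{Min}(T)=X_T\times\mathbb E^2$, the $\mathbb E^2$-components of $\hat U_i$ and $\hat U_{i+1}$ are positive multiples of $\hat y$.

The elements $z_r,z_y,z_{U_i},z_{U_{i+1}}$ are independent, because $U_i$ and $U_{i+1}$ meet in $y$ and do not cover all reflections. By Lemma 3.3, $X_T$ is hyperbolic. So the $X_T$-components of $\hat U_i$ and $\hat U_{i+1}$ are nonzero and point to distinct boundary points, which are at angle $\pi$. Again (F4) applies.

The hexagon is thus a closed local geodesic of length less than $2\pi$. This contradicts (F1). ∎

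## 8. Proof of Theorem C

We recall the definitions from [BM]. A *spindle* is a closed zigzag of at least four distinct elements of an interval $[z,w]$ with two properties. The neighbours of each peak $x$ are complements in $[z,x]$, and the neighbours of each valley $x$ are complements in $[x,w]$. The spindle is *short* if its length in the diagonal link of the interval is less than $2\pi$.

In rank $n$, the edge between ranks $i<j$ has length
$$\theta_{ij}=\arccos\sqrt{\frac{i(n-j)}{j(n-i)}},$$
and a triangle $x<y<z$ has a right angle at $y$ [BM, §4].

**Rank 6.** Let $P$ consist of two chains $0<p<p'<1$ and $0<q<q'<1$. Its complex is two orthoschemes glued along their diagonal, so it is CAT(0). The complex of $P\times P$ is the metric product [BM, Remark 5.3], so it is CAT(0) too.

Checking each coordinate shows that
$$(p,0)<(1,p')>(q,p')<(q,1)>(0,q')<(p,q')>(p,0)$$
is a spindle. Its ranks are $1,5,3,4,2,3$, so its length is
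$$\arccos\tfrac15+2\arccos\tfrac1{\sqrt5}+\tfrac{5\pi}6\approx355.3^\circ.$$
This spindle is short.

**Rank 7.** Take an element $f$ of rank 2, elements $a,b,p_1,p_2$ of rank 3, elements $e,h,q_1,q_2$ of rank 4, and an element $g$ of rank 5. Generate an order by
$$a<e<g,\qquad f<e,\qquad f<b<g,\qquad b<h>p_1<q_1>p_2<q_2>a.$$
Adjoin a minimum of rank 0 and a maximum of rank 7. Subdivide each cover relation that skips ranks into a saturated chain. This gives a bounded graded poset.

The peaks of a spindle have at least two lower covers, and its valleys have at least two upper covers. So the valleys lie among $a,b,f,p_1,p_2$. Each peak is a minimal upper bound of its two neighbours, so the possible peaks and pairs of neighbours are
$$e:\{a,f\};\quad g:\{a,b\};\quad h:\{f,p_1\}\text{ or }\{b,p_1\};\quad q_1:\{p_1,p_2\};\quad q_2:\{p_2,a\}.$$
Thus a spindle consists of the path $Z=(h,p_1,q_1,p_2,q_2,a)$ together with either $(a,e,f,h)$ or $(a,g,b,h)$. Since $\theta_{24}=\theta_{35}$, both have length $6\theta_{34}+2\theta_{24}\approx362.04^\circ$. There is no short spindle.

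The diagonal link deformation retracts onto the complex spanned by the ten named elements. This complex is the arc $Z$ attached to the disc formed by the triangles $aeg$, $feg$, $fbg$ and $fbh$. Because of the right angles at $e$ and $b$, the disc is a union of two congruent spherical triangles $afg$ and $hgf$. Their sides are $\theta_{24}+\theta_{34}$, $\theta_{24}$, and the common side $\theta_{25}$.

The median $m$ to the common side satisfies
$$\cos m=\frac{\cos(\theta_{24}+\theta_{34})+\cos\theta_{24}}{2\cos(\theta_{25}/2)}=\frac{\sqrt7(\sqrt3-1)}8.$$
The two medians and $Z$ form a homotopically nontrivial loop of length $2m+5\theta_{34}\approx359.03^\circ$. In a CAT(1) space, every loop shorter than $2\pi$ is null-homotopic. So the diagonal link is not CAT(1), and the orthoscheme complex is not CAT(0). ∎
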